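\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{corollaryA}{Corollary A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cA}{\mathcal{A}}

\title{A non-exact group, explicitly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

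\begin{abstract}
We define a finitely generated group by a closed formula in the binary digits of $2\times 2$ matrices, and prove that its Cayley graph contains an isometrically embedded expander. The group does not have Yu's Property A, so it is not exact, and it does not embed coarsely into a Hilbert space. In contrast to the earlier constructions of such groups, ours involves no random choice and no search, and the word problem can be solved in polynomial time. As an application we obtain a finitely presented non-exact group with polynomial Dehn function. The proof combines graphical small cancellation with the expansiveness of hyperbolic automorphisms of the torus.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}\label{sec:main}

Yu's \emph{Property A} \cite{Yu} is a weak form of amenability that makes sense for metric spaces. It yields a coarse embedding into a Hilbert space and therefore, for spaces of bounded geometry, the coarse Baum--Connes conjecture. A finitely generated group has Property A if and only if it is \emph{exact}, and if and only if it acts amenably on some compact space \cite{HR,GK,Oz}.

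Exactness is known for many classes of groups, including hyperbolic groups \cite{Ad}, linear groups \cite{GHW} and CAT(0) cubical groups \cite{BCGNW}. Recently Blufstein, Chepoi, Gui and Osajda \cite{BCGO1} added large-type Artin groups and the finitely presented classical $C(6)$ and graphical $C(3)$--$T(6)$ groups. As they point out, counterexamples have only two sources, Gromov's random groups \cite{Gr} and Osajda's graphical small cancellation groups \cite{Os20}, and essentially every other group in the literature is expected to be exact.

Both sources are probabilistic. The relators are read along the cycles of a sequence of finite graphs, and a suitable labelling of the edges is shown to exist without being exhibited. This leaves two basic questions. Can a non-exact group be written down? Is exactness forced by a fast solution of the word problem, or by a polynomial isoperimetric inequality? We show that the answer to the first question is yes and the answer to the second is no.

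\medskip

Here is the complete definition of our group. Put
\[
a=\begin{pmatrix}10&-1\\1&0\end{pmatrix},\qquad
b=\begin{pmatrix}5&6\\4&5\end{pmatrix},\qquad
k_n=2^{(n+5)^2},\qquad q_n=2^{256k_n}\qquad(n\ge 0).
\]
For $n\ge1$ let $\Theta_n$ be the graph with vertex set $\SL_2(\Z/q_n\Z)$ and with oriented edges from each vertex $g$ to $ag$ and to $bg$. The \emph{colour} $c(g)$ of a vertex $g$ of $\Theta_n$ has two parts.
\begin{itemize}
\item \emph{The digits.} For each of the four entries $x$ of $g$ and each $j=1,\dots,256$, record the integer $\lfloor 64\{x/2^{jk_n}\}\rfloor$, where $\{\cdot\}$ is the fractional part. This is a block of six consecutive binary digits of $x$.
\item \emph{The mark.} Let $ge_1$ be the first column of $g$. For $1\le m<n$ define the real number $h_m(g)$ by
\[
2^{-h_m(g)}=\text{the Euclidean distance from }2^{k_m-k_n}ge_1\text{ to }\Z^2 .
\]
Call $g$ \emph{$m$-marked} if $ik_m\le h_m(g)<ik_m+8k_{m-1}$ for some integer $i\ge1$. Record one bit, which says whether $g$ is \emph{marked}, that is, $m$-marked for some $m$.
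\end{itemize}
The colours lie in a finite set that does not depend on $n$. Let $\cA$ be the set of all triples $(c,s,c')$, where $c,c'$ are colours and $s\in\{a,b\}$. Label the edge from $g$ to $sg$ by $(c(g),s,c(sg))\in\cA$, and define
\[
H=\langle\,\cA\mid\text{the labels of all closed paths in }\Theta_1,\Theta_2,\dots\,\rangle .
\]

\begin{mtheorem}
This presentation satisfies the graphical $C'(1/7)$ condition. The group $H$ is finitely generated and torsion-free, and its Cayley graph contains an isometrically embedded expander. In particular, $H$ does not have Yu's Property A, it is not exact, and it admits no coarse embedding into a Hilbert space.
\end{mtheorem}

To our knowledge this is the first explicit non-exact group. Apart from the basic theorem of graphical small cancellation, the proof that $H$ fails Property A is elementary and is given in full. The expansion of the graphs is a theorem of Bourgain and Varj\'u \cite{BV}. It is not needed for the failure of Property A. We now turn to applications.

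\subsubsection*{The word problem}
The relators of $H$ that come from $\Theta_n$ have length at least a constant multiple of $\log|\Theta_n|$, and the shortest ones have about this length. An efficient algorithm therefore cannot afford to list the vertices of $\Theta_n$. With our labelling it does not have to, because the position of a path can be computed directly from its label.

\begin{corollaryA}
The word problem in $H$ is solvable in deterministic polynomial time.
\end{corollaryA}

\subsubsection*{Isoperimetric inequalities}
The groups shown to be exact in \cite{BCGO1} are systolic, and so they satisfy a quadratic isoperimetric inequality. It is natural to ask how much exactness has to do with such inequalities. Corollary A and the embedding theorem of Birget, Ol'shanskii, Rips and Sapir \cite{BORS} show that a polynomial one is not enough.

\begin{corollaryB}
There is a finitely presented group $G$ with polynomial Dehn function whose Cayley graph contains a bi-Lipschitz embedded expander. In particular, $G$ is not exact and admits no coarse embedding into a Hilbert space.
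\end{corollaryB}

We do not obtain a quadratic bound; see Section~\ref{sec:final}.

\subsubsection*{Higher index theory}
The known consequences of containing an expander \cite{HLS,BGLMPS} now apply to an explicit group, and to a group with polynomial Dehn function.

\begin{corollaryC}
The groups $H$ and $G$ do not satisfy the Baum--Connes conjecture with coefficients. Neither of them embeds coarsely into a Banach space with the Property \textup{(H)} of Kasparov and Yu.
\end{corollaryC}

\subsection{Related results}

The idea of placing an expander in a group by reading relators along its cycles is due to Gromov \cite{Gr}, whose random labelling gives a weak embedding; see \cite{AD} for details. Osajda \cite{Os20} used the Lov\'asz Local Lemma to find labellings that satisfy the graphical small cancellation condition, and so obtained isometric embeddings. Esperet and Giocanti \cite{EG} reduced the number of labels by a counting argument. Osajda's labellings also lead to residually finite examples \cite{Os18}.

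A search through all labellings makes these presentations recursive, so Higman's theorem gives finitely presented examples. Sapir \cite{Sa} even obtained fundamental groups of closed aspherical manifolds. The search gives no polynomial bound for the word problem or for the Dehn function, and we know of no earlier non-exact group with either bound. For positive results beyond \cite{BCGO1}, on the dimension of systolic complexes, see \cite{BCGO2}.

Explicit \emph{graphs} of the required kind have been available for a long time. Our girth estimate is the one of Margulis \cite{Ma}, and Arzhantseva and Biswas \cite{AB} studied such congruence quotients with these applications in mind. What is new here is the labelling. Like Osajda, we treat separately the repetitions of a word within one graph and the repetitions between two graphs. For the first task we use the classical fact that an orbit of a hyperbolic toral automorphism is determined by its itinerary through a fine partition \cite{AW}. The cone estimate that makes this uniform over all reduced words is standard for Schottky groups; compare \cite{ABY}. Lemma~\ref{lem:girthA} is a special case of a theorem of Willett \cite{Wi}.

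\subsection{Organization}

A vertex of $\Theta_n$ determines $256$ pairs of points of the torus $\R^2/\Z^2$, and its digits record their approximate positions. Two orbits on the torus that stay close for a long time are exponentially close in the middle. It follows that a path of length $2k_n$ is determined by its label, while the girth of $\Theta_n$ exceeds $64k_n$. The marks deal with a path in $\Theta_n$ that shadows a path in a smaller graph $\Theta_m$. Such a path must contain a long run of marked vertices, and $\Theta_m$ has no such run.

Section~\ref{sec:prelim} recalls graphical small cancellation and Property A. Section~\ref{sec:orbits} contains the estimates for orbits. The digits and the marks are analysed in Section~\ref{sec:pieces}, and the Main Theorem is proved in Section~\ref{sec:proof}. We prove Corollary A in Section~\ref{sec:word}, and Corollaries B and C in Section~\ref{sec:fp}. Section~\ref{sec:final} collects remarks and questions.

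\section{Preliminaries}\label{sec:prelim}

\subsection{Labelled graphs}

Let $\Theta$ be a graph whose edges are oriented and labelled by elements of a finite set $\cA$. Every path carries a word in $\cA^{\pm1}$, its \emph{label}; an edge traversed against its orientation contributes the inverse letter. The \emph{length} of a path is the number of its edges, and a path is \emph{reduced} if it does not backtrack. The labelling is \emph{reduced} if every reduced path has a freely reduced label. In that case a path is determined by its label together with any one of its vertices and the position of that vertex.

A \emph{piece} is a reduced path whose label is also the label of a different path in $\Theta$. A reduced labelling satisfies the \emph{$C'(\lambda)$ condition} if every piece contained in a simple closed path of length $\ell$ has length less than $\lambda\ell$. We write $\langle\cA\mid\Theta\rangle$ for the group generated by $\cA$ whose relators are the labels of the closed paths in $\Theta$.

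\begin{theorem}[\cite{Ol,Gru,GS}]\label{thm:sc}
Let $\Theta$ be a disjoint union of finite graphs with a reduced labelling that satisfies $C'(1/6)$, and let $\Gamma=\langle\cA\mid\Theta\rangle$.
\begin{enumerate}
\item The group $\Gamma$ is torsion-free.
\item Each component of $\Theta$ embeds isometrically into the Cayley graph of $\Gamma$ with respect to $\cA$.
\item Let $w$ be a nonempty cyclically reduced word that is trivial in $\Gamma$. Then $\Theta$ contains a simple closed path $PP'$ such that the label of $P$ is a subword of a cyclic permutation of $w$, and $P'$ is a concatenation of at most three pieces \textup{(}possibly none\textup{)}.
\end{enumerate}
\end{theorem}

Item (3) is Greendlinger's lemma \cite[Chapter V]{LS}. It is applied to a van Kampen diagram whose faces are labelled by simple closed paths and whose interior arcs are pieces. Such diagrams are provided by \cite{Gru}.

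\subsection{Yu's Property A}

\begin{definition}
A connected graph $X$ of bounded degree, with vertex set $V$, has \emph{Property A} if for every $\epsilon>0$ there are an integer $D$ and nonempty finite sets $A_x\subseteq V\times\mathbb N$, for $x\in V$, such that
\begin{itemize}
\item $|A_x\triangle A_y|\le\epsilon|A_x\cap A_y|$ whenever $x$ and $y$ are adjacent, and
\item $A_x\subseteq B_D(x)\times\mathbb N$, where $B_D(x)$ is the ball of radius $D$ about $x$.
\end{itemize}
A finitely generated group has Property A if its Cayley graph does.
\end{definition}

Property A passes to subgroups; see \cite{NY} for this and for the other standard facts that we use. We include a proof of the following obstruction, since it is short.

\begin{lemma}\label{lem:girthA}
If $X$ contains isometric copies of finite connected $4$-regular graphs of arbitrarily large girth, then $X$ does not have Property A.
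\end{lemma}

\begin{proof}
Suppose that $D$ and the sets $A_x$ are as above for $\epsilon=1/2$. Choose such a subgraph $Y$ of girth greater than $4D+1$. For $\omega\in V\times\mathbb N$ let $U_\omega$ be the set of vertices $x$ of $Y$ with $\omega\in A_x$. This set has diameter at most $2D$ in $Y$, so it spans a forest in $Y$. Hence at least $2|U_\omega|$ edges of $Y$ have exactly one endpoint in $U_\omega$. Summing over the vertices $x$ and the edges $xy$ of $Y$, we get
\[
2\sum_x|A_x|=2\sum_\omega|U_\omega|\le\sum_{xy}|A_x\triangle A_y|\le\frac14\sum_{xy}\big(|A_x|+|A_y|\big)=\sum_x|A_x| ,
\]
which is impossible.
\end{proof}

\section{Orbits in the plane and on the torus}\label{sec:orbits}

Let $S=\{a,a^{-1},b,b^{-1}\}$. We write $|v|$ for the Euclidean norm of $v\in\R^2$. For a point $y$ of the torus $\T^2=\R^2/\Z^2$ we write $|y|$ for the least norm of a lift of $y$.

The matrix $a^{-1}$ is the conjugate of $a$ by the exchange of coordinates. Moreover
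\[
b=TaT^{-1},\qquad\text{where}\quad T=\begin{pmatrix}1&1\\1&-1\end{pmatrix},
\]
and $T/\sqrt2$ is orthogonal. So all elements of $S$ have the same operator norm, which is at most $\sqrt{102}<11$. Consequently
\begin{equation}\label{eq:norm}
|sy|\le 11|y|\qquad\text{for all $s\in S$ and all $y$ in $\R^2$ or in $\T^2$.}
\end{equation}
Define four open cones in $\R^2$ by
\[
C_a=\{(x,y):3|y|<|x|\},\quad C_{a^{-1}}=\{(x,y):3|x|<|y|\},\quad C_b=TC_a,\quad C_{b^{-1}}=TC_{a^{-1}}.
\]
Their axes are the two coordinate axes and the two diagonals. Since $\arctan(1/3)<\pi/8$, they are pairwise disjoint. The vector $v_*=(5,2)$ lies in none of them.

\begin{lemma}\label{lem:pingpong}
Let $s\in S$, and let $v$ be a nonzero vector outside $C_{s^{-1}}$. Then $sv\in C_s$ and $|sv|\ge2|v|$.
\end{lemma}

\begin{proof}
By the conjugations above we may assume that $s=a$. Let $v=(x,y)$. Then $|y|\le3|x|$, so $x\ne0$ and $|v|\le\sqrt{10}\,|x|$. We have $av=(10x-y,x)$ and $|10x-y|\ge7|x|$. Hence $av\in C_a$ and $|av|\ge7|x|\ge2|v|$.
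\end{proof}

A sequence $s_1,\dots,s_\ell$ in $S$ is \emph{reduced} if $s_{i+1}\ne s_i^{-1}$ for all $i$. Its \emph{value} is the matrix $s_\ell\cdots s_1$.

\begin{corollary}\label{cor:free}
If $\gamma$ is the value of a reduced sequence $s_1,\dots,s_\ell$ with $\ell\ge1$, then $\gamma v_*\in C_{s_\ell}$. In particular $\gamma\ne1$, so $a$ and $b$ freely generate a free group.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:pingpong} repeatedly, using that $C_{s_i}$ is disjoint from $C_{s_{i+1}^{-1}}$.
\end{proof}

An \emph{orbit segment} in $\R^2$ or in $\T^2$ is a sequence of points $y_0,\dots,y_\ell$ together with a reduced sequence $s_1,\dots,s_\ell$ such that $y_i=s_iy_{i-1}$ for all $i$. The next lemma says that a small orbit segment first contracts and then expands, with at most one exceptional step in between.

\begin{lemma}\label{lem:valley}
Let $y_0,\dots,y_\ell$ be an orbit segment in $\R^2$ or in $\T^2$ with $|y_i|<1/32$ for all $i$.
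\begin{enumerate}
\item There is $p\in\{0,\dots,\ell\}$ such that $|y_{i-1}|\ge2|y_i|$ for $1\le i<p$, and $|y_i|\ge2|y_{i-1}|$ for $p<i\le\ell$.
\item We have $|y_i|<2^{-5-\min(i,\ell-i)}$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the case of the torus, let $v_i\in\R^2$ be the shortest lift of $y_i$. By \eqref{eq:norm} the integer vector $v_i-s_iv_{i-1}$ has norm less than $12/32$, so it vanishes. It is therefore enough to treat the plane. We may also assume that the $y_i$ are nonzero, since otherwise all of them vanish.

Let $p$ be the least index in $\{0,\dots,\ell-1\}$ with $y_p\notin C_{s_{p+1}^{-1}}$, and let $p=\ell$ if there is none. If $p<\ell$, then Lemma~\ref{lem:pingpong} gives $|y_{p+1}|\ge2|y_p|$ and $y_{p+1}\in C_{s_{p+1}}$. As the sequence is reduced and the cones are disjoint, the same argument applies to every later step. Now let $1\le i<p$. Then $y_i\in C_{s_{i+1}^{-1}}$, so $y_i\notin C_{s_i}$. Lemma~\ref{lem:pingpong}, applied to $s_i^{-1}$, gives $|y_{i-1}|\ge2|y_i|$. This proves (1).

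By (1) we have $|y_0|\ge2^i|y_i|$ if $i<p$, and $|y_\ell|\ge2^{\ell-i}|y_i|$ if $i\ge p$. This proves (2).
\end{proof}

\section{Digits and marks}\label{sec:pieces}

We return to the labelled graphs $\Theta_n$ of Section~\ref{sec:main}. Each vertex has one outgoing and one incoming edge of type $a$, and likewise for $b$. Since the type is part of the label, the labelling is reduced. A reduced path in $\Theta_n$ is a sequence of vertices $g_0,\dots,g_\ell$ with $g_i=s_ig_{i-1}$ for a reduced sequence $s_1,\dots,s_\ell$. If $\ell\ge1$, its label determines all the $s_i$ and all the colours $c(g_i)$.

\begin{lemma}\label{lem:girth}
The girth of $\Theta_n$ is greater than $64k_n$.
\end{lemma}

\begin{proof}
A reduced closed path of length $\ell\ge1$ gives a reduced sequence whose value $\gamma$ is congruent to $1$ modulo $q_n$. By Corollary~\ref{cor:free} the integer matrix $\gamma-1$ is nonzero, so one of its entries has absolute value at least $q_n$. By \eqref{eq:norm} we get $2^{256k_n}=q_n\le11^\ell+1<16^\ell$.
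\end{proof}

Let $e_1,e_2$ be the standard basis of $\R^2$. For a vertex $g$ of $\Theta_n$, for $1\le j\le256$ and for $e\in\{e_1,e_2\}$, the point
\[
\pi_{j,e}(g)=2^{-jk_n}ge\in\T^2
\]
is well defined, and $\pi_{j,e}(sg)=s\,\pi_{j,e}(g)$ for $s\in S$. Divide the torus into $64^2$ half-open squares of side $1/64$. The digits of $g$ say which square contains each of the points $\pi_{j,e}(g)$. These squares have diameter $\sqrt2/64<1/32$, so we obtain the following.

\begin{lemma}\label{lem:shadow}
Let $g_0,\dots,g_\ell$ and $g'_0,\dots,g'_\ell$ be reduced paths with the same label, possibly in different graphs, with $\ell\ge1$. Then for all $j$ and $e$ the points $\pi_{j,e}(g_i)-\pi_{j,e}(g'_i)$ form an orbit segment in $\T^2$, and all of them have norm less than $1/32$. \qed
\end{lemma}

\subsection{Paths in the same graph}

\begin{proposition}\label{prop:same}
Two reduced paths of length $2k_n$ in $\Theta_n$ with the same label are equal.
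\end{proposition}

\begin{proof}
Write $k=k_n$, and let $g$ and $g'$ be the middle vertices of the two paths. Lemmas~\ref{lem:shadow} and~\ref{lem:valley}(2) give
\[
|\pi_{j,e}(g)-\pi_{j,e}(g')|<2^{-k-5}\qquad\text{for all $j$ and $e$.}
\]
We show by induction on $j$ that $g\equiv g'$ modulo $2^{jk}$. This is trivial for $j=0$. If $g\equiv g'$ modulo $2^{(j-1)k}$, then $\pi_{j,e}(g)-\pi_{j,e}(g')$ lies in $2^{-k}\Z^2/\Z^2$. Every nonzero element of this group has norm at least $2^{-k}$, so the difference vanishes for both choices of $e$. This is the statement for $j$.

For $j=256$ we get $g=g'$. Since the labelling is reduced, the paths are equal.
\end{proof}

\subsection{Paths in different graphs}

Let $1\le m<n$. For a vertex $g$ of $\Theta_n$ put
\[
z_m(g)=2^{k_m}\pi_{1,e_1}(g)=2^{k_m-k_n}ge_1\in\T^2 .
\]
As $\det g=1$, the column $ge_1$ has an odd entry, so $z_m(g)\ne0$. Thus $h_m(g)=-\log_2|z_m(g)|$ is a well-defined real number. We call the intervals
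\[
[\,ik_m,\;ik_m+8k_{m-1}),\qquad i=1,2,\dots,
\]
the \emph{$m$-windows}, so that $g$ is $m$-marked exactly when $h_m(g)$ lies in an $m$-window. We have
\begin{equation}\label{eq:ratio}
k_m/k_{m-1}=2^{2m+9},
\end{equation}
and in particular the gap between two consecutive $m$-windows is longer than $k_m/2$.

Along a reduced path in $\Theta_n$ the points $z_m(g_i)$ form an orbit segment. This has two consequences.
\begin{itemize}
\item[(a)] The values of $h_m$ at adjacent vertices differ by less than $4$. This follows from \eqref{eq:norm}, applied to $s$ and to $s^{-1}$.
\item[(b)] If $h_m>5$ at every vertex of a reduced path, then after deleting at most one edge the path falls into at most two subpaths, on each of which $h_m$ is monotone and changes by at least $1$ at every step. This is Lemma~\ref{lem:valley}(1).
\end{itemize}

We first show that runs of marked vertices are short.

\begin{lemma}\label{lem:few}
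Every reduced path in $\Theta_n$ with at least $k_{n-1}$ vertices contains a vertex that is not marked.
\end{lemma}

\begin{proof}
Let the path have $t\ge k_{n-1}$ vertices, and fix $m$ with $1\le m<n$. Consider a subpath with at most $k_m/8$ vertices that contains an $m$-marked vertex. By (a), any two values of $h_m$ on this subpath differ by less than $k_m/2$. So all these values exceed $k_m/2>5$, and they meet only one $m$-window. By (b), the subpath contains at most $2\cdot8k_{m-1}$ vertices that are $m$-marked.

Since $t\ge k_m$, the vertices of the whole path can be covered by $\lceil8t/k_m\rceil\le9t/k_m$ subpaths with at most $k_m/8$ vertices each. By \eqref{eq:ratio} the path therefore contains at most
\[
\frac{9t}{k_m}\cdot16k_{m-1}=144\cdot2^{-2m-9}\,t
\]
vertices that are $m$-marked. Summing over $m\ge1$, we find that at most $3t/32$ of its vertices are marked.
\end{proof}

On the other hand, shadowing a smaller graph forces a long run of marked vertices.

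\begin{proposition}\label{prop:different}
Let $1\le m<n$. No reduced path of length $9k_m$ in $\Theta_n$ has the same label as a path in $\Theta_m$.
\end{proposition}

\begin{proof}
Suppose that $g_0,\dots,g_{9k_m}$ in $\Theta_n$ and $g'_0,\dots,g'_{9k_m}$ in $\Theta_m$ are reduced paths with the same label. Put
\[
y_i=\pi_{1,e_1}(g_i)-\pi_{1,e_1}(g'_i)=2^{-k_n}g_ie_1-2^{-k_m}g'_ie_1\in\T^2 .
\]
Multiplication by $2^{k_m}$ kills the second term, so $2^{k_m}y_i=z_m(g_i)$. For $2k_m\le i\le7k_m$, Lemmas~\ref{lem:shadow} and~\ref{lem:valley}(2) give $|y_i|<2^{-2k_m}$. Hence $|z_m(g_i)|\le2^{k_m}|y_i|<2^{-k_m}$, that is,
\[
h_m(g_i)>k_m\qquad\text{for }2k_m\le i\le7k_m .
\]

Apply (b) to this middle part, which has length $5k_m$. It contains a subpath of length $2k_m$ on which $h_m$ is monotone and changes by at least $1$ at every step. The values of $h_m$ on that subpath span an interval of length at least $2k_m$ inside $(k_m,\infty)$. Such an interval contains an entire $m$-window. By monotonicity, the vertices whose values lie in this window are consecutive. By (a) there are at least $8k_{m-1}/4=2k_{m-1}$ of them.

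These vertices $g_i$ are marked. The mark is part of the colour, so the corresponding vertices $g'_i$ are marked too. We have found a reduced path in $\Theta_m$ with at least $2k_{m-1}$ vertices, all of them marked. This contradicts Lemma~\ref{lem:few}.
\end{proof}

\section{The proof of the Main Theorem}\label{sec:proof}

Let $\Theta$ be the disjoint union of the labelled graphs $\Theta_n$ for $n\ge1$, so that $H=\langle\cA\mid\Theta\rangle$.

\begin{proposition}\label{prop:pieces}
Every piece of $\Theta$ that lies in $\Theta_n$ has length less than $9k_n$.
\end{proposition}

\begin{proof}
Let $P$ be a reduced path in $\Theta_n$ of length at least $9k_n$, and let $P'$ be a path in some $\Theta_m$ with the same label. Then $P'$ is reduced as well. If $m\ne n$, the initial subpaths of length $9k_{\min(m,n)}$ contradict Proposition~\ref{prop:different}. So $m=n$. By Proposition~\ref{prop:same} the initial subpaths of length $2k_n$ coincide, and hence $P'=P$.
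\end{proof}

For the statement about expanders we use the following result.

\begin{theorem}[\cite{BV}]\label{thm:BV}
Let $S$ be a finite symmetric subset of $\SL_d(\Z)$ that generates a Zariski dense subgroup $\Gamma$ of $\SL_d$. Then the Cayley graphs, with respect to $S$, of the images of $\Gamma$ in $\SL_d(\Z/q\Z)$ form a family of expanders as $q$ runs through the positive integers.
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
By Lemma~\ref{lem:girth} a simple closed path in $\Theta_n$ is longer than $64k_n$, and by Proposition~\ref{prop:pieces} a piece in it is shorter than $9k_n$. Since $9/64<1/7$, the labelling satisfies $C'(1/7)$. By Theorem~\ref{thm:sc} the group $H$ is torsion-free, and every component of every $\Theta_n$ embeds isometrically into its Cayley graph.

These components are finite $4$-regular graphs whose girth tends to infinity. By Lemma~\ref{lem:girthA} the group $H$ does not have Property A. Equivalently, it is not exact \cite{HR,GK,Oz}.

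The component of the identity in $\Theta_n$ is the Cayley graph of the image of $\langle a,b\rangle$ in $\SL_2(\Z/q_n\Z)$. By Corollary~\ref{cor:free} the group $\langle a,b\rangle$ is not virtually solvable, so it is Zariski dense in $\SL_2$. By Theorem~\ref{thm:BV} these components form an expander. A space that contains an expander admits no coarse embedding into a Hilbert space \cite{Gr,NY}.
\end{proof}

\section{The word problem is polynomial}\label{sec:word}

In this section we prove Corollary A by showing that Dehn's algorithm can be carried out in polynomial time.

A vertex of $\Theta_n$ is written with $O(k_n)$ binary digits, and its colour can be computed in time polynomial in $k_n$. This is clear for the digits. For the mark, note that the $m$-windows have integer endpoints, so it suffices to compute $\lfloor h_m(g)\rfloor$ for each $m<n$. That is done by comparing the rational number $|z_m(g)|^2$ with powers of $4$.

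The first lemma is an effective version of Proposition~\ref{prop:same}.

\begin{lemma}\label{lem:decode}
There is an algorithm which, given $n$ and a freely reduced word $u$ in $\cA^{\pm1}$ of length at least $2k_n$, decides whether $u$ is the label of a path in $\Theta_n$, and finds that path if it is. The running time is polynomial in the length of $u$.
\end{lemma}

\begin{proof}
Write $k=k_n$. Suppose that $u$ labels a path $g_0,g_1,\dots$ in $\Theta_n$. We explain how to compute $g_k$ from the first $2k$ letters of $u$. These letters give us $s_1,\dots,s_{2k}$ and the colours of $g_0,\dots,g_{2k}$.

Fix $j$ and $e$, and let $x_i\in[0,1)^2$ be the lift of $\pi_{j,e}(g_i)$. The colour of $g_i$ gives a closed square $Q_i$ of side $1/64$ that contains $x_i$. Let $o_i$ be its lower left corner. There are vectors $t_i\in\Z^2$ such that
\begin{equation}\label{eq:system}
x_i=s_ix_{i-1}+t_i\quad(1\le i\le2k),\qquad x_i\in Q_i\quad(0\le i\le2k).
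\end{equation}
By \eqref{eq:norm} we have $|t_i-(o_i-s_io_{i-1})|<12/32<1/2$. So each $t_i$ can be computed by rounding.

Now regard \eqref{eq:system} as a system for unknown points of $\R^2$. The equations express every $x_i$ as an affine function of $x_k$, with integer coefficients that have $O(k)$ binary digits. The system thus becomes a list of $O(k)$ linear inequalities for $x_k$. They define a nonempty compact polygon, and we find one of its vertices $x'_k$ by trying all pairs of boundary lines.

The difference of two solutions of \eqref{eq:system} is an orbit segment in $\R^2$ whose points have norm less than $1/32$. By Lemma~\ref{lem:valley}(2) the true point $x_k$ satisfies $|x_k-x'_k|<2^{-k-5}$. If we already know $g_k$ modulo $2^{(j-1)k}$, then we know $x_k$ modulo $2^{-k}\Z^2$, and we recover $x_k$ by rounding. Doing this for $e=e_1$ and $e=e_2$ gives $g_k$ modulo $2^{jk}$. After $256$ rounds we know $g_k$.

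On an arbitrary input the algorithm runs this procedure and rejects if some step fails. Otherwise it checks that the resulting matrix has determinant $1$ modulo $q_n$. It then computes the path through this matrix prescribed by the $s_i$, computes the label of that path, and compares the label with $u$.
\end{proof}

\begin{lemma}\label{lem:short}
There is an algorithm which, given vertices $g,g'$ of $\Theta_n$, decides whether they are joined by a path of length less than $27k_n$, and finds such a path if there is one. The running time is polynomial in $k_n$.
\end{lemma}

\begin{proof}
We look for a reduced sequence of length $\ell<27k_n$ whose value $\gamma$ is congruent to $g'g^{-1}$ modulo $q_n$. By \eqref{eq:norm} the entries of $\gamma$ have absolute value at most $11^\ell<2^{108k_n}<q_n/2$. So the only candidate for $\gamma$ is the lift of $g'g^{-1}$ whose entries have least absolute value.

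If $\gamma=1$ we are done. Otherwise, by Corollary~\ref{cor:free}, the last term $s$ of the sequence must satisfy $\gamma v_*\in C_s$. At most one $s\in S$ does so, and we reject if none does. We replace $\gamma$ by $s^{-1}\gamma$ and repeat. We accept if the identity is reached in fewer than $27k_n$ steps.
\end{proof}

\begin{proof}[Proof of Corollary A]
Let $w$ be a word in $\cA^{\pm1}$. We may assume that it is cyclically reduced. Run through all $n$ with $37k_n\le|w|$, and through all subwords $u$ of cyclic permutations of $w$ with $|u|\ge37k_n$. Use Lemma~\ref{lem:decode} to test whether $u$ labels a path in $\Theta_n$. If it does, use Lemma~\ref{lem:short} to look for a path of length less than $27k_n$ with the same endpoints. If one is found, replace $u$ by its label, reduce cyclically, and start again.

A replacement shortens the word and does not change its conjugacy class in $H$. So there are at most $|w|$ replacements, and the total running time is polynomial in $|w|$. If the process reaches the empty word, then $w$ is trivial in $H$.

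Conversely, suppose that the current word is nonempty and trivial in $H$. Let $PP'$ be a simple closed path in some $\Theta_n$, as in Theorem~\ref{thm:sc}(3). By Proposition~\ref{prop:pieces} the path $P'$ is shorter than $27k_n$. By Lemma~\ref{lem:girth} the path $P$ is longer than $64k_n-27k_n=37k_n$. By Proposition~\ref{prop:same} it is the only path in $\Theta_n$ with its label. So a replacement is found. Hence $w$ is trivial in $H$ if and only if the process ends with the empty word.
\end{proof}

\section{A finitely presented example}\label{sec:fp}

Recall that a finitely presented group has \emph{polynomial Dehn function} if there is a polynomial $f$ such that every trivial word of length $\ell$ is a product of at most $f(\ell)$ conjugates of relators and their inverses.

\begin{theorem}[\cite{BORS}]\label{thm:BORS}
Let $\Gamma$ be a finitely generated group whose word problem is solvable in nondeterministic polynomial time. Then $\Gamma$ is an undistorted subgroup of a finitely presented group with polynomial Dehn function.
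\end{theorem}

\begin{proof}[Proof of Corollary B]
By Corollary A and Theorem~\ref{thm:BORS}, the group $H$ is an undistorted subgroup of a finitely presented group $G$ with polynomial Dehn function. The expander given by the Main Theorem embeds isometrically into $H$, and hence into $G$ with uniform bi-Lipschitz constants. So $G$ admits no coarse embedding into a Hilbert space, and in particular it is not exact.
\end{proof}

\begin{proof}[Proof of Corollary C]
Both groups contain a coarsely embedded expander. Higson, Lafforgue and Skandalis \cite{HLS} proved that for every finitely generated group with this property the Baum--Connes assembly map fails to be an isomorphism for some commutative coefficient algebra. By \cite{BGLMPS}, a Banach space into which an expander embeds coarsely does not have Property (H).
\end{proof}

\section{Final remarks and further questions}\label{sec:final}

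The number $256$ enters only through the girth. If we replace it by an integer $J\ge256$, both in the definition of $q_n$ and in the range of $j$, then the girth of $\Theta_n$ exceeds $Jk_n/4$ and Proposition~\ref{prop:pieces} is unchanged. The presentation then satisfies $C'(36/J)$, so the small cancellation constant can be made as small as we like.

We have not tried to keep the alphabet small. If desired, the embedding of Higman, Neumann and Neumann \cite[Chapter IV]{LS}, which is an explicit substitution, places $H$ in a group with two generators.

The degree of the polynomial in Corollary B comes from the general embedding theorem and is large. Our argument does not reach the quadratic case, which is the one relevant to nonpositive curvature.

\begin{question}
Is there a non-exact group with quadratic Dehn function? Is there a non-exact automatic group?
\end{question}

The group $H$ contains an expander, so it does not distinguish Property A from coarse embeddability. Osajda \cite{Os20} constructed groups that do, by passing to covers of his labelled graphs that carry walls.

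\begin{problem}
Find explicit covers of the graphs $\Theta_n$ that define a non-exact group with the Haagerup property and with word problem solvable in polynomial time.
\end{problem}

\end{document}
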